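# The Probability of a Small New Eigenvalue in a Random Cover of a Closed Hyperbolic Surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Magee, Puder and van Handel proved that a uniformly random degree $n$ cover of a closed hyperbolic surface has, with high probability, no new Laplace eigenvalue below a fixed $\Lambda<1/4$. In this article we find the probability of the exceptional event asymptotically. For all but countably many $\Lambda$ it equals $(N+o(1))n^{-\tau}$, where $\tau$ and $N$ are positive integers. Here $-\tau$ is the largest Euler characteristic of a *tangle*, meaning a finitely generated subgroup of the surface group whose quotient surface has an eigenvalue below $\Lambda$, and $N$ counts the conjugacy classes of tangles that attain it. We also show that a typical exceptional cover contains one of these tangles, and that its small new eigenvalues approximate those of the tangle.

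## 1. Introduction

Let $X$ be a closed, connected, orientable hyperbolic surface of genus $g$, and let $0<\Lambda<1/4$. Following the bound $3/16$ of [MNP], it was shown in [MPvH] that a random cover of $X$ of degree $n$ has a new eigenvalue below $\Lambda$ with probability tending to zero. A polynomial rate for $\Lambda\to1/4$ is given in [HMT1]. These arguments use the $1/n$ expansion of expected traces to first order, which can bound the probability by $O(1/n)$. They leave open how large the probability really is, and what the exceptional covers look like. The goal of this article is to answer both questions.

For graphs such questions go back to Friedman [F], who traced large eigenvalues to small subgraphs called *tangles*. Friedman and Kohler [FK] defined the *tangle power* of a model of random covers, and showed that it gives the order of the exceptional probability over a regular Ramanujan base. The "staircase" dependence of this order on the threshold was found in [CGTV] for random regular graphs, and by Parraud [Pa] for polynomials in random permutations with non-negative coefficients. All of this concerns independent permutations, whereas the permutations defining a cover of $X$ satisfy a relation. Tangles also play a central role for Weil–Petersson surfaces [AM].

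In rough terms our proof is as follows. We write the expected number of closed lifts of a closed geodesic as a sum over finite 2-complexes, each contributing according to its Euler characteristic. A maximum principle shows that such a complex exists only if the geodesic runs at least twice along each long edge that it uses in a certain graph. Apart from those lying in a tangle, there are too few such geodesics to affect the spectrum below $\Lambda$. The complexes that belong to a tangle also arise from random covers of the tangle itself, so the theorem of Puder and Parzanchevski on free groups evaluates their sum. A positivity argument then converts this information on geodesics into information on eigenvalues.

Section 2 fixes notation, and Section 3 states our theorems and the results that we quote. Section 4 counts geodesics. Sections 5 and 6 develop the expansion and bound its leading coefficient. Section 7 treats covers that contain a tangle, and Section 8 completes the proofs.

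## 2. The Main Definitions

### 2.1. Random Covers

Write $X=\Gamma\backslash\mathbb H$. We use $\ell(\gamma)$ for the translation length of $\gamma\in\Gamma$, and $[\gamma]$ for its conjugacy class. Sums over $[\gamma]$ omit the identity.

Let $\phi$ be uniformly distributed in $\mathrm{Hom}(\Gamma,S_n)$, and set $X_\phi=\Gamma\backslash(\mathbb H\times[n])$. A function on $X_\phi$ is *new* if it sums to zero on every fibre over $X$. The *new eigenvalues* are those of the Laplacian on new functions. Eigenvalues are always counted with multiplicity.

We write $\mathrm{fix}(\gamma)$ for the number of fixed points of $\phi(\gamma)$, and $\mathrm{fix}(H)$ for the number of common fixed points of a subgroup $H$.

### 2.2. Subgroups and Tangles

For a finitely generated $H\le\Gamma$, set $X_H=H\backslash\mathbb H$. The *order* of a group or a complex, denoted $\mathrm{ord}$, is minus its Euler characteristic. Either $H$ is free, of infinite index and of order $\mathrm{rank}(H)-1$, or it has finite index and order $(2g-2)[\Gamma:H]$.

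Let $\delta(H)$ be the critical exponent of $H$. We use the following standard facts for non-cyclic $H$; see [B].

- The series $\sum e^{-\sigma\ell(\gamma)}$ over the conjugacy classes of $H$ has abscissa of convergence $\delta(H)$. If $H$ is free then $\delta(H)<1$.
- The spectrum of $X_H$ below $1/4$ consists of finitely many eigenvalues. It is nonempty exactly when $\delta(H)>1/2$, and its least element is then $\delta(H)(1-\delta(H))$.
- The Selberg zeta function $Z_H(z)$ is entire of finite order. Its zeros in $\mathrm{Re}\,z>1/2$ are, with multiplicity, the $z$ for which $z(1-z)$ is an eigenvalue of $X_H$.

**Definition 2.1.** Let $0<\Lambda<1/4$. A *tangle* is a finitely generated $H\le\Gamma$ such that $X_H$ has an eigenvalue below $\Lambda$. The *tangle power* $\tau=\tau(\Lambda)$ is the least order of a tangle, and a tangle of this order is *minimal*. We say that $\Lambda$ is *regular* if it is not an eigenvalue of any $X_H$ with $\mathrm{ord}(H)\le2g-2$.

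Since $\Gamma$ is a tangle and cyclic groups are not, $1\le\tau\le2g-2$. All but countably many $\Lambda$ are regular.

## 3. Main Results

### 3.1. The First Main Theorem

**Theorem 3.1.** *Let $\Lambda\in(0,1/4)$ be regular. The number $N$ of conjugacy classes of minimal tangles is finite, and as $n\to\infty$,*
$$\mathrm{Prob}[X_\phi\text{ has a new eigenvalue below }\Lambda]=(N+o(1))\,n^{-\tau}.$$

### 3.2. A More Precise Form

**Theorem 3.2.** *Let $\Lambda$ be regular, and let $H_1,\dots,H_N$ represent the classes of minimal tangles. Fix $\epsilon>0$ and compact sets $C_i\subset X_{H_i}$. Up to an event of probability $o(n^{-\tau})$, the event in Theorem 3.1 is a disjoint union of events $A_1,\dots,A_N$, each of probability $(1+o(1))n^{-\tau}$, such that on $A_i$:*

1. *$X_{H_i}$ covers a component of $X_\phi$ by a map that is injective on $C_i$;*
2. *the new eigenvalues of $X_\phi$ below $\Lambda$ are in bijection with the eigenvalues of $X_{H_i}$ below $\Lambda$, and corresponding ones differ by at most $\epsilon$.*

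**Corollary 3.3.** *There is a $\Lambda_0=\Lambda_0(X)>0$ such that $X_\phi$ has a new eigenvalue below $\Lambda_0$ with probability $(1+o(1))n^{2-2g}$, while it is connected and has such an eigenvalue with probability $o(n^{2-2g})$.*

We make no claim about non-regular $\Lambda$, or about lower order terms.

### 3.3. Results Needed from Other Articles

**Theorem 3.4** ([MPvH, Theorem 1.7]). *There are numbers $u_i(\gamma)$ and a constant $C$ such that, if $\gamma$ has word length at most $q$ and $n\ge Cq^C$, then*
$$\Big|\mathbb E[\mathrm{fix}(\gamma)-1]-\sum_{i=-1}^{q-1}u_i(\gamma)n^{-i}\Big|\le(Cq)^{Cq}n^{-q}.$$

Give $X$ the cell structure of the standard presentation of $\Gamma$, and lift it to all covers. Magee and Puder call certain subcomplexes of covers *boundary reduced*. We need only the following facts.

**Theorem 3.5** ([MP, Theorem 1.3 and Sections 2 and 5]).

1. *Let $J\le\Gamma$ be finitely generated, and let $k$ be the least order of a finitely generated subgroup containing $J$. The number $M$ of such subgroups of order $k$ is finite, and $\mathbb E[\mathrm{fix}(J)]=Mn^{-k}+O(n^{-k-1})$.*
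2. *Each finite connected subcomplex of a cover lies in a finite connected boundary reduced one. If $Y$ is a finite disjoint union of finite boundary reduced complexes, then the expected number of embeddings of $Y$ in $X_\phi$, over $X$, is $O(n^{-\mathrm{ord}(Y)})$.*

**Theorem 3.6** ([PP, Theorem 1.8]). *Let $\gamma\ne1$ lie in a finitely generated free group $H$. Let $r$ be the least rank of a subgroup of $H$ that contains $\gamma$ as a non-primitive element, i.e., not as a member of a basis, and let $M$ be the (finite) number of such subgroups of rank $r$. Under a uniform homomorphism $H\to S_n$, the expected number of fixed points of $\gamma$ is $1+Mn^{1-r}+O(n^{-r})$. If there is no such subgroup, it is $1$.*

## 4. Counting Doubled Geodesics

### 4.1. Spines

Let $H$ be free with $1\le\mathrm{ord}(H)\le2g-2$. The *hull* of $H$ is the convex hull of its limit set, and the quotient of the hull by $H$ is the convex core of $X_H$. The core has area $2\pi\,\mathrm{ord}(H)$, and the injectivity radius of $X_H$ is at least that of $X$. By packing discs along a shortest segment to the boundary, we see that each point of the core is within a distance $r_0=r_0(X)$ of the boundary.

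The *spine* is the set of points of the core with two or more shortest segments to the boundary. It is a finite graph with geodesic edges and vertices of degree at least three, and the core retracts onto it along these segments [BE]. It therefore has at most $3\,\mathrm{ord}(H)$ edges.

The spine lifts to a tree in the hull. If $y$ is interior to an edge of this tree, its two segments form a *cross-cut* $c_y\subset B(y,r_0)$, which separates the hull as $y$ separates the tree. Distinct cross-cuts are disjoint.

Each $1\ne\gamma\in H$ has a geodesic axis $A$ and an axis in the tree. The latter projects to the cyclically reduced circuit of $\gamma$ in the spine. The line $A$ meets the cross-cuts of the tree axis, and its first meetings with them occur in their order along the tree axis.

**Definition 4.1.** We say that $\gamma$ is *$L_0$-doubled in $H$* if its circuit traverses no edge of length at least $L_0$ exactly once.

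### 4.2. The Counting Lemma

Let $\delta_k$ be the supremum of $\delta(H)$ over free $H\le\Gamma$ of order at most $k$, so $\delta_0=0$. For words in a free group, counting by double traversal is due to Puder [Pu].

**Lemma 4.2.** *Let $1\le k\le2g-2$, $L_0\ge3$ and $\sigma>\max(1/2,\delta_{k-1})$. There is a finite set $\mathcal E$ of conjugacy classes of subgroups with the following properties. Let $\mathcal H$ be the family of non-cyclic free subgroups of order at most $k$ whose class is not in $\mathcal E$. Then*

1. *$\delta(H)\le\sigma$ for each $H\in\mathcal H$;*
2. *$\sum e^{-\sigma\ell(\gamma)}<\infty$, the sum being over the classes $[\gamma]$ in $\Gamma$ with $\gamma$ $L_0$-doubled in some $H\in\mathcal H$.*

*Proof.* Fix $o\in\mathbb H$ and put $|u|=d(o,uo)$. We will choose $L_0<L_1<\dots<L_{3k+1}$ in turn. For each $H$ there is a $j\le3k$ such that no edge of the spine has length in $[L_j,L_{j+1})$, and it suffices to treat each $j$ separately. Call an edge *long* if its length is at least $L_{j+1}$. A *cluster* is a component left after deleting the long edges. Below, $C_j$ denotes constants depending only on $X$ and $L_j$.

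For each cluster $a$, choose a spanning tree, a lift $T_a$ of it, and $t_a\in\Gamma$ with $t_ao$ within $\mathrm{diam}\,X$ of $T_a$. Take the stabilizer in $H$ of the lifted cluster containing $T_a$, and conjugate it by $t_a^{-1}$. The resulting *cluster group* is generated by elements with $|u|\le C_j$, so it belongs to a finite family $\mathcal F_j$ that is independent of $H$.

Put the classes of the members of $\mathcal F_j$ into $\mathcal E$. This accounts for every $H$ without a long edge. If $H$ has a long edge, its cluster groups have order less than $k$, and hence exponent less than $\sigma$. Let $M_j<\infty$ be the sum of $\sum_{h\in J}e^{-\sigma|h|}$ over all $J\in\mathcal F_j$ with $\delta(J)<\sigma$.

Let $e$ be an oriented long edge from cluster $a$ to cluster $b$. Its lift that starts on $T_a$ ends on $hT_b$ for some $h\in H$. Set $u_e=t_a^{-1}ht_b$. Reversing $e$ inverts $u_e$, and $|u_e|\ge L_{j+1}-C_j$.

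If the circuit of $\gamma$ uses no long edge, then $\gamma$ is conjugate into a cluster group, and such classes contribute a finite amount. Suppose that it uses the long edges $e_1,\dots,e_m$ in this order. Then $\gamma$ is conjugate to
$$u_{e_1}h_1\cdots u_{e_m}h_m,$$
with each $h_i$ in a cluster group. Up to a common translation, the partial products take $o$ to within $C_j$ of the successive endpoints of the long edges on the tree axis. Cutting $A$ at cross-cuts at distance one from these endpoints gives
$$\ell(\gamma)\ge\sum_{i=1}^m\big(|u_{e_i}|+|h_i|\big)-C_jm.\tag{1}$$

Define $\eta>0$ by
$$\eta^2=\sum_{u\in\Gamma,\ |u|\ge L_{j+1}-C_j}e^{-2\sigma|u|}.$$
Since $2\sigma>1=\delta(\Gamma)$, we may choose $L_{j+1}$ so large that $\beta=6kM_je^{\sigma C_j}\eta\le1/2$.

For a fixed $H$ there are at most $(6k)^m$ sequences $(e_i)$, and $e^{-\sigma|u_e|}\le\eta$. By (1), the classes of $H$ with a given $m$ contribute at most $\beta^m$. This proves the first claim.

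For the second, we must also sum over the possible values of each $u_e$ that occurs. An edge traversed $m_e\ge2$ times contributes at most
$$\sum_{|u|\ge L_{j+1}-C_j}e^{-m_e\sigma|u|}\le\eta^{m_e}.$$
So the total for a given $m$ is again at most $\beta^m$. ∎

**Corollary 4.3.** *For $k\le2g-2$ we have $\delta_k<1$. If $\Lambda=s(1-s)$ is regular, with $s>1/2$, then $\delta_{\tau-1}<s$, and there are finitely many classes of minimal tangles. Each minimal tangle is its own normalizer.*

*Proof.* If $\delta_k>\max(1/2,\delta_{k-1})$, then Lemma 4.2(1) shows that the supremum $\delta_k$ is attained. By induction it is attained whenever it exceeds $1/2$. Hence $\delta_k<1$.

By definition $\delta_{\tau-1}\le s$, and equality would contradict regularity. Finiteness now follows from Lemma 4.2(1), since $\Gamma$ is the only non-free subgroup of order at most $2g-2$.

Finally, a tangle $H$ has finite index $i$ in its normalizer. The normalizer is then a tangle of order $\mathrm{ord}(H)/i$, so $i=1$ if $H$ is minimal. ∎

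## 5. Expected Fixed Points as a Sum over Diagrams

In this section and the next, $\gamma\ne1$ is fixed and $n\to\infty$. No uniformity in $\gamma$ is needed. Expanding the surface relation in characters, truncating, and applying Weingarten calculus to the remaining terms follows the approach of [MP], [M], [MPvH] and [C]. We give the details, since we need the leading weights exactly.

### 5.1. The Cell Structure

Choose a strictly convex fundamental $4g$-gon with the standard side pairings [K]. After a small perturbation, its vertices lie on no axis of an element of $\Gamma$. The dual cell structure on $X$ has one vertex, $2g$ edges, and one cell with boundary $R=[a_1,b_1]\cdots[a_g,b_g]$. Thus edges of a cover correspond to sides of the tiling, and cells correspond to vertices of the tiling.

The sides crossed by the closed geodesic of $\gamma$ give a closed edge path $w$, of length $m$ say. After conjugating, we may assume that $w$ represents $\gamma$. A line never returns to a convex tile, so no nonempty cyclic subword of $w$ is trivial in $\Gamma$.

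### 5.2. Truncating the Character Expansion

For $\kappa\vdash n$, let $\chi_\kappa$ be the irreducible character of $S_n$ and $d_\kappa$ its degree. The *level* of $\kappa$ is $n-\kappa_1$. Let $D_t=\sum d_\kappa\chi_\kappa$, summed over $\kappa$ of level $t$. Then $\sum_tD_t$ is $n!$ times the indicator of the identity. We write $\mathbb E_0$ for expectation over independent uniform permutations on the edges.

**Lemma 5.1.** *For each $k$ and all sufficiently large fixed $T$,*
$$\mathbb E[\mathrm{fix}(\gamma)-1]=\big(1+O(1/n)\big)\sum_{t\le T}\mathbb E_0\big[(\mathrm{fix}(w)-1)D_t(R)\big]+O(n^{-k-1}).$$

*Proof.* By Frobenius' formula, the left side equals
$$\sum_\kappa d_\kappa\,\mathbb E_0\big[(\mathrm{fix}(w)-1)\chi_\kappa(R)\big]\Big/\sum_\kappa d_\kappa^{2-2g}.$$
Transposed partitions contribute equally, because $R$ is even. By [LS], the sum of $d_\kappa^{2-2g}$ over those $\kappa$ whose first row and first column are both at most $n-T$ is $O(n^{-(2g-2)T})$. In particular the denominator is $2+O(1/n)$. So it suffices to bound each term of the numerator by $n^Cd_\kappa^{2-2g}$, with $C=C(g,m)$.

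The function $\mathrm{fix}(w)-1$ is a signed sum of at most $n^m+1$ indicators. Each depends only on the values of the generators on a set of at most $m$ points. Let $G$ be the pointwise stabilizer of that set, and condition on these values. Then a pair of generators has the form $a=a_0\alpha$, $b=b_0\beta$, with $\alpha,\beta$ independent and uniform in $G$.

The representation $\rho$ belonging to $\kappa$ restricts on $G$ to at most $n^m$ irreducible summands, each of dimension at least $d_\kappa/n^m$. Write $U=\rho(b_0)$ and $V=\rho(a_0)^{-1}$ in the corresponding blocks. By Schur orthogonality, applied to $\alpha$ and then to $\beta$, the $(i,l)$ block of
$$\mathbb E\big[\rho(\alpha)U\rho(\beta)\rho(\alpha)^{-1}V\rho(\beta)^{-1}\big]$$
is $\sum_jV_{jl}U_{ij}/\dim(i)^2$, summed over those $j$ for which the summands $i,j,l$ are isomorphic. Hence $\|\mathbb E\rho([a,b])\|\le n^{4m}/d_\kappa^2$. Multiplying over the $g$ commutators and taking the trace gives the bound. ∎

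### 5.3. The Corner Matrices

Fix $t$. The group $S_n\times S_t$ acts on the functions on $t$-tuples of distinct elements of $[n]$. Let $P$ be the projection onto the level $t$ part of this space. By Pieri's rule, this part is $\bigoplus_{\xi\vdash t}V_{(n-t,\xi)}\otimes V_\xi$.

Extend the matrix $P(I,J)$ by zero to all tuples. Its sum over any one coordinate of $I$ or $J$ vanishes, since level $t$ does not occur among functions on $(t-1)$-tuples.

The hook formula gives
$$d_{(n-t,\xi)}=\binom nt d_\xi\prod_{\square\in\xi}\Big(1-\frac1{n-t+1-\mathrm{cont}(\square)}\Big).$$
Let $\omega=\sum_\pi\omega_\pi\pi$ be the central element of $\mathbb C[S_t]$ obtained by replacing the contents in this product with the Jucys–Murphy elements. Then
$$D_t(\sigma)=\binom nt\mathrm{Trace}(\omega P\sigma),\qquad P(I,I\pi)=\omega_\pi.\tag{2}$$
The second formula follows by computing $\mathrm{Trace}(P\pi)$. Expanding the product in powers of $1/n$ gives $\omega_{\rm id}=1+O(1/n)$, and $\omega_\pi=O(n^{-|\pi|-1})$ for $\pi\neq\mathrm{id}$. Here $|\pi|$ is the length of $\pi$ in transpositions.

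For tuples $I,J$, each with distinct entries, form the graph on $I\cup J$ with an edge from $I_a$ to $J_a$ for each $a$. It is a union of directed paths and cycles. Let $b(I,J)$ be its number of vertices minus its number of components. Call $(I,J)$ *plain* if $I_a\ne J_{a'}$ whenever $a\ne a'$.

**Lemma 5.2.** *With $b=b(I,J)$, the $(I,J)$ entries of both $P$ and $\omega P$ are*
$$n^{-b}\big((-1)^b\,\mathbb 1_{\rm plain}+O(1/n)\big).$$

*Proof.* For $P$ we induct on the number of paths, the case of no paths being (2). If a path ends at $J_a$, summing over the $a$-th coordinate of $J$ gives
$$P(I,J)=-\frac1{n-|I\cup J|+1}\sum_{y\in I\setminus J}P(I,J^{a\to y}).$$
When $y$ is the start of the same path, the path closes to a cycle and $b$ drops by one. The new pair is plain exactly when the old one is. For every other $y$ the value of $b$ is unchanged, so that term is absorbed in the error.

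For $\omega P$, use the bounds on $\omega_\pi$ and the inequality $b(I\pi,J)\ge b(I,J)-|\pi|$. ∎

### 5.4. Diagrams

We need the expansion over more general complexes than $X$. Let $K$ be a finite subcomplex of a cover of $X$, containing a closed lift of $w$, which we also call $w$. Assign an integer $t(c)\ge0$ to each cell $c$ of $K$, and let $R_c$ be the boundary of $c$.

The *strands* are $w$ and $t(c)$ labelled copies of each $R_c$. A *leg* is one step of a strand. A *joint* is a place where a strand passes from one leg to the next. Each leg lies over an edge of $K$, and has a tail and a head according to the orientation of that edge.

**Definition 5.3.** A *diagram over $K$* consists, for each edge $e$, of two partitions $p_e,q_e$ of the legs over $e$. We require each block to have at least two legs, and to have at most one leg from any one side of a cell.

A diagram defines a 2-complex $Z$ mapping to $K$, and we use $Z$ for the diagram as well:

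- the vertices are the classes of ends of legs, where we identify tails in a block of $p_e$, heads in a block of $q_e$, and the two ends at each joint;
- the edges are the blocks of the common refinements $p_e\wedge q_e$;
- there is one cell for each strand other than $w$.

To *cut* a joint is to omit its identification. A set $B$ of joints is *allowed* if cutting it increases the number of vertices by $|B|$, and afterwards no two different strands share a vertex at the same corner of the same cell of $K$. With $\mu$ the Möbius function of the partition lattice, set
$$\mathrm{wt}(Z)=\prod_e\mu(p_e\wedge q_e,p_e)\,\mu(p_e\wedge q_e,q_e)\sum_{B\text{ allowed}}(-1)^{|B|}.$$

**Lemma 5.4.** *Summing over all diagrams with the given $t(c)$,*
$$\mathbb E_0\Big[(\mathrm{fix}(w)-1)\prod_cD_{t(c)}(R_c)\Big]=\sum_Zn^{-\mathrm{ord}(Z)}\Big(\frac{\mathrm{wt}(Z)}{\prod_ct(c)!}+O(1/n)\Big).$$

*Proof.* Use (2), inserting the projection $P$ at every corner of each cell and the factor $\omega$ at one corner. Similarly, $\mathrm{fix}(w)-1$ is a trace with the $t=1$ projection inserted at every joint of $w$. Expand in matrix entries, so that each end of a leg carries an index in $[n]$.

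Let $i,j$ be the vectors of tail and head indices over $e$. The probability that a uniform permutation takes $i$ to $j$ is $1/(n)_{|r|}$ if $i,j$ have the same equality pattern $r$, and is zero otherwise. By Möbius inversion it equals $\sum_{p,q}\mathrm{Wg}(p,q)$, summed over those $p,q$ on whose blocks $i,j$ are respectively constant, where
$$\mathrm{Wg}(p,q)=\sum_{r\le p\wedge q}\frac{\mu(r,p)\mu(r,q)}{(n)_{|r|}}=n^{-|p\wedge q|}\big(\mu(p\wedge q,p)\mu(p\wedge q,q)+O(1/n)\big).$$
A singleton block contributes zero, because the coordinate sums of a corner matrix vanish. A block with two legs from one side of a cell contributes zero, because corner matrices vanish on tuples with a repeated entry. So only diagrams remain.

Fix a diagram whose complex has $v$ vertices, $E$ edges and $f$ cells. Fix also the equality pattern of $(I,J)$ at each corner, and let $b$ be the sum of the numbers $b(I,J)$. The blocks and these equalities divide the ends into $v_0$ classes. There are at most $n^{v_0}$ index assignments, so by Lemma 5.2 they contribute $O(n^{v_0-b-E+f})$.

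Identifying the ends at all joints lowers the number of classes by at most $b$, and leaves at most $v$ classes. Thus $v_0-b\le v$, and the contribution is $O(n^{-\mathrm{ord}(Z)})$.

This order is reached only if all corners are plain, $v_0-b=v$, and the required inequalities of indices can be satisfied. These conditions say that the joints with unequal indices form an allowed set. In that case there are $n^{v_0}(1+O(1/n))$ assignments, and Lemma 5.2 gives the sign. ∎

## 6. The Leading Coefficient

For a connected diagram $Z$ over $X$, let $H(Z)\le\Gamma$ be the image of $\pi_1(Z)$, based at the start of $w$. It contains $\gamma$.

### 6.1. Diagrams of Small Order

**Lemma 6.1.** *In a diagram over $X$, each component not containing $w$ has positive order. A connected diagram of order at most $2g-2$ is of one of two kinds:*

1. *$H(Z)$ is free and $\mathrm{ord}\,H(Z)\le\mathrm{ord}(Z)$;*
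2. *$Z=X$. There is one such diagram, and its weight is $1$.*

*Proof.* At a vertex not visited by $w$, each block has exactly one leg from each of the two sides of its edge. Passing alternately through joints and blocks, we see that such a vertex carries corners of all $4g$ types. So a component with $f$ cells that misses $w$ has at most $f$ vertices and at least $2gf$ edges. Its order is at least $(2g-2)f$.

Now let $Z$ be connected, and divide its cells into classes by adjacency along edges. Each edge lies on at most two sides of cells, so a class with a free edge can be collapsed. If all classes collapse, then $H(Z)$ is generated by $\mathrm{ord}(Z)+1\le2g-1$ elements. It therefore has infinite index, and we are in case (1).

A class of $f$ cells without a free edge has $2gf$ edges and at most $f$ vertices, so its order is at least $(2g-2)f$. After the collapses, we can build $Z$ from this class by attaching edges, which does not lower the order, and further such classes, which raises it. Hence $f=1$ and $Z=X\vee Z'$ with $Z'$ contractible.

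The path $w$ uses no edge of $Z'$, since it has no trivial cyclic subword. Lift $Z'$ to the universal cover of $X$. Every vertex of its finite image, except perhaps the image of the wedge point, has all its neighbours in the image. The Cayley graph of $\Gamma$ minus one vertex is infinite and connected, so $Z'$ is a point.

Thus $t=1$, and every $p_e$ and $q_e$ has a single block. The joints of the cell link the $4g$ blocks in a cycle, so only the empty set of joints is allowed. The weight is therefore $1$. ∎

Suppose that $Z$ lifts to $X_H$, with $H$ free, and let $t(c)$ count the cells of $Z$ over the cell $c$ of $X_H$. Definition 5.3 has two consequences:

- **(a)** The values of $t$ on the two sides of an edge differ by at most the number of times that $w$ traverses the edge.
- **(b)** If $w$ traverses an edge exactly once, then $t>0$ on at least one side of it.

Since $t$ has finite support, (a) shows that $t\le m$, and that $t$ is supported on the bounded components of the complement of $w$. So only finitely many connected diagrams lift to $X_H$ compatibly with a given lift of $w$.

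### 6.2. A Maximum Principle

**Lemma 6.2.** *There is an $L_0=L_0(X)\ge3$ with the following property. If $\gamma$ is not a proper power and $Z$ is as in Lemma 6.1(1), then $H=H(Z)$ is non-cyclic and $\gamma$ is $L_0$-doubled in $H$.*

*Proof.* Let $V\subset\mathbb H$ be the set of tiling vertices at which $t>0$. It is finite modulo $H$. The number of times that $w$ traverses the edge dual to a side is the number of cosets $h\langle\gamma\rangle$ in $H$ for which $hA$ crosses that side.

By strict convexity of the polygon there is an $\alpha>0$ such that, at a tiling vertex, every direction is within $\pi/2-\alpha$ of some side. The distance to a convex set is a convex function. So there is a $c_0>0$ such that, from any tiling vertex outside a closed convex set, some side stays outside the set and increases the distance to it by at least $c_0$.

It follows that $V$ lies in the hull of $H$. Otherwise take a point of $V$ farthest from the hull and follow such a side. No $hA$ crosses this side, so by (a) its other end is a point of $V$ that is farther still.

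Next we claim that, for a suitable $D=D(X)$, no point $x\in A$ has both of these properties:

- no $hA$ with $h\in H\setminus\langle\gamma\rangle$ meets $B(x,D)$;
- each point of the hull in $B(x,D)$ is within $2r_0$ of $A$.

Indeed, $A$ crosses a side of a tile containing $x$, and by (b) one end of that side is in $V$. From this end, repeatedly follow sides that increase the distance to $A$ by at least $c_0$. After boundedly many steps the distance exceeds $2r_0$. If $D$ is large, these steps stay in $B(x,D)$, so by (a) they stay in $V$, and hence in the hull. This contradiction proves the claim.

If $H$ were cyclic, then $H=\langle\gamma\rangle$, and every point of $A$ would have both properties. So $H$ is non-cyclic.

Put $L_0=2D+4r_0+4$. Suppose that the circuit of $\gamma$ traverses some edge of length at least $L_0$ exactly once. Let $e$ be a lift of this edge on the tree axis, let $y$ be its midpoint, and let $y_\pm$ be its points at distance one from the ends. Take $x\in A\cap c_y$.

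The intersection of the hull with $B(x,D)$ is convex, and it misses the balls $B(y_\pm,r_0)$. So it lies between $c_{y_-}$ and $c_{y_+}$, and is therefore within $2r_0$ of $A$.

For $h\notin\langle\gamma\rangle$, the tree axis of $h\gamma h^{-1}$ does not contain $e$. So both ends of $hA$ lie beyond the same one of these two cross-cuts, say $c_{y_-}$. If $hA$ met $B(x,D)$, it would do so between two points of $c_{y_-}$, and hence inside $B(y_-,r_0)$. This is impossible. Thus $x$ has both properties, contrary to the claim. ∎

### 6.3. Comparison with Free Groups

From now on $\Lambda=s(1-s)$ is regular, with $s>1/2$. Let $\mathcal B$ consist of the classes of proper powers, together with the classes of elements that are $L_0$-doubled in some non-cyclic free subgroup of order at most $\tau$ that is not a tangle.

Apply Lemma 4.2 with $k=\tau$ and an exponent below $s$, as Corollary 4.3 permits. The finitely many relevant classes in $\mathcal E$ that are not tangles have exponent less than $s$, by regularity. Proper powers have exponent at most $1/2$. So we may fix $\sigma\in(1/2,s)$ such that
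$$\sum_{[\gamma]\in\mathcal B}\ell(\gamma)^Ce^{-\sigma\ell(\gamma)}<\infty\quad\text{for every }C.\tag{3}$$
We take $\sigma$ so close to $s$ that no $X_{H_i}$ has an eigenvalue in $[\Lambda,\sigma(1-\sigma)]$.

**Lemma 6.3.** *If $[\gamma]\notin\mathcal B$, then $u_i(\gamma)=0$ for $i<\tau$, and $u_\tau(\gamma)$ is at most the number of minimal tangles containing $\gamma$.*

*Proof.* By Lemmas 6.1 and 6.2, each diagram over $X$ of order at most $\tau$ is connected, has order exactly $\tau$, and has a minimal tangle as its group. Only finitely many minimal tangles contain $\gamma$, since each $X_{H_i}$ has finitely many closed geodesics of a given length. So there are finitely many such diagrams.

Let $c(J)$ be the sum of $\mathrm{wt}(Z)/t!$ over those with $H(Z)=J$. Lemmas 5.1 and 5.4 give
$$\mathbb E[\mathrm{fix}(\gamma)-1]=n^{-\tau}\sum_Jc(J)+O(n^{-\tau-1}).$$
If $\Gamma$ is a minimal tangle, then $c(\Gamma)=1$ by Lemma 6.1. It remains to show that $c(J)\le1$ for free $J$.

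Let $H\ni\gamma$ be any free subgroup of order $\tau$. Take a finite connected subcomplex of $X_H$ that contains $w$ and carries $\pi_1(X_H)$, and add its bounded complementary components. The result $K$ has $\pi_1(K)=H$ and collapses to a graph.

Put independent uniform permutations on the edges of $K$, and weight them by $\prod_c\sum_tD_t(R_c)$. Along the collapse, each relation determines the permutation on a free edge. Hence the weight has mean one, and it produces a uniform homomorphism $H\to S_n$.

Only boundedly many values of the $t(c)$ contribute, independently of $n$. Indeed, averaging over the free edge of $c$ gives zero unless $t(c)\le m+t(c')$, where $c'$ is the previously collapsed cell across that edge, with $t(c')=0$ if there is none. So Lemma 5.4 expresses $\mathbb E_{\mathrm{Hom}(H,S_n)}[\mathrm{fix}(\gamma)-1]$ as a finite sum over diagrams over $K$. These are connected, because by (a) a component missing $w$ would cover every cell of $X_H$.

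The diagrams over $K$ project to exactly the connected diagrams over $X$ with $H(Z)\le H$. Indeed, each of the latter lifts uniquely once the lift of $w$ is fixed, and the lift lies in $K$ by (a). Each diagram over $K$ corresponds to $t!/\prod_ct(c)!$ labelled diagrams over $X$, where $t=\sum_c t(c)$.

Projection also preserves the weight. The Möbius function is multiplicative over blocks. The allowed sets are the same, since corners of the same type in different cells of $K$ lie at different vertices of $K$. Therefore
$$\mathbb E_{\mathrm{Hom}(H,S_n)}[\mathrm{fix}(\gamma)-1]=n^{-\tau}\sum_{J\le H}c(J)+O(n^{-\tau-1}).$$

Let $c'(J)$ be $1$ if $J$ has order $\tau$ and contains $\gamma$ as a non-primitive element, and $0$ otherwise. Theorem 3.6 now gives
$$\sum_{J\le H}c(J)=\sum_{J\le H}c'(J).$$
This holds for every free $H\ni\gamma$ of order $\tau$, and both sums have finitely many nonzero terms. If $c$ and $c'$ differed, taking for $H$ a minimal subgroup at which they differ would give a contradiction. So $c(J)=c'(J)\le1$. ∎

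## 7. Covers that Contain a Tangle

Let $F\subset\Gamma$ be finite. Say that $x\in[n]$ is *of type $i$* if its stabilizer contains $H_i$ and contains no element of $F\setminus H_i$. Then $X_{H_i}$ covers the component of $x$. If $F$ is large enough, this covering is injective on any prescribed compact set.

Let $A_i(F)$ be the event that there is exactly one point of type $i$, and none of any other type.

**Lemma 7.1.** *For all sufficiently large $F$, we have $\mathrm{Prob}[A_i(F)]=(1+O(1/n))n^{-\tau}$.*

*Proof.* The number of points of type $i$ is
$$\sum_{F'\subset F\setminus H_i}(-1)^{|F'|}\,\mathrm{fix}(\langle H_i,F'\rangle).$$
Every finitely generated group containing $H_i$ is a tangle, so has order at least $\tau$. By Theorem 3.5(1), the expected number is $Mn^{-\tau}+O(n^{-\tau-1})$, where $M$ counts the groups of order $\tau$ that contain $H_i$ and miss $F\setminus H_i$. For large $F$ we have $M=1$.

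It now suffices to show that the expected number of pairs $(x,i)\ne(x',j)$, with $x$ of type $i$ and $x'$ of type $j$, is $O(n^{-2\tau})$. Choose finite connected boundary reduced subcomplexes $Y_i\subset X_{H_i}$ that contain the base vertex and carry the fundamental group. Then $\mathrm{ord}(Y_i)\ge\tau$. For large $F$, such a pair gives embeddings of $Y_i$ and $Y_j$ in $X_\phi$.

If the two images meet, then $x'=\phi(u)x$ for some $u$ in a finite set independent of $F$. For large $F$ this forces $u^{-1}H_ju\subset H_i$ and $uH_iu^{-1}\subset H_j$. So $i=j$, and $u\in H_i$ by Corollary 4.3. Then $x=x'$, a contradiction.

The images are therefore disjoint, and Theorem 3.5(2), applied to $Y_i\sqcup Y_j$, gives the bound. ∎

The projection step in the next lemma is the one used for graphs in the fundamental subgraph lemma of [FK], which follows Friedman and Tillich [FT].

**Lemma 7.2.** *Let $\lambda_1,\dots,\lambda_{m_i}$ be the eigenvalues of $X_{H_i}$ below $\Lambda$, and let $\epsilon>0$. If $F$ and $n$ are large, then on $A_i(F)$ the cover has $m_i$ new eigenvalues, counted with multiplicity, that are respectively within $\epsilon$ of these.*

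*Proof.* Approximate orthonormal eigenfunctions by smooth compactly supported functions $\psi_j$ for which $\|(\Delta-\lambda_j)\psi_j\|$ is as small as we like. For large $F$, these can be transplanted to $X_\phi$.

Their supports meet each fibre in a bounded number of points. By Cauchy–Schwarz, projecting onto the new functions changes them by $O(n^{-1/2})$ in norm. This projection commutes with $\Delta$. So the projected functions are almost orthonormal approximate eigenfunctions, and the spectral theorem gives the claim. ∎

## 8. Proofs of Theorems 3.1 and 3.2

### 8.1. Smooth Expansions

We use the polynomial method of [CGTV], in the non-rational form of [MPvH]. We apply it to the Selberg trace formula, as [HMT2] does for Weil–Petersson surfaces.

Let $\varphi=\psi*\psi$, where $\psi\ge0$ is smooth, even, nonzero and supported in $[-1/2,1/2]$. Put $f(z)=\int\varphi(y)e^{zy}\,dy$, scaled so that $f(1/2)=1$.

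To an eigenvalue $\lambda=1/4-z^2$ we associate $x_\lambda=f(z)\in[0,1]$. This number is strictly decreasing in $\lambda\in[0,1/4]$, and is at most $f(0)$ for $\lambda\ge1/4$. Define a positive measure on $[0,1]$ by
$$\mu_n(Q)=\mathbb E\sum_{\lambda\text{ new}}x_\lambda Q(x_\lambda).$$

Let $W(\gamma)=\ell(\gamma_0)/(2\sinh(\ell(\gamma)/2))$, where $\gamma_0$ generates the centralizer of $\gamma$. The trace formula gives, for $j\ge1$,
$$\mu_n(x^{j-1})=(n-1)I_j+\sum_{[\gamma]}W(\gamma)\,\varphi^{*j}(\ell(\gamma))\,\mathbb E[\mathrm{fix}(\gamma)-1],\tag{4}$$
where $0\le I_j\le Cf(0)^j$. In particular $\mu_n(1)\le Cn$.

**Lemma 8.1.** *There are linear functionals $\nu_{-1},\dots,\nu_\tau$ on $C^\infty[0,1]$, each bounded in some $C^r$ norm, such that*
$$\mu_n(Q)=\sum_{i=-1}^\tau\nu_i(Q)n^{-i}+O_Q(n^{-\tau-1}).$$
*Moreover, $|u_i(\gamma)|\le C(1+\ell(\gamma))^C$ for $i\le\tau$.*

*Proof.* Let $Q$ be a polynomial of degree less than $p$, with $|Q|\le1$ on $[0,1]$. By linearity, $\mu_n(Q)$ has the form (4), with $\varphi^{*j}$ replaced by a function supported in $[-p,p]$. By Fourier inversion, this function is bounded independently of $Q$.

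The classes of length at most $p$ have total weight $O(e^p)$. They have representatives of word length at most $q=Cp$, and we may assume $q\ge2\tau+4$. Theorem 3.4 gives a polynomial $G$ of degree at most $q$, and an integer $n_0\ge4q^2$ bounded by a polynomial in $q$, such that
$$|\mu_n(Q)/n-G(1/n)|\le n^{-\tau-2}\qquad(n\ge n_0).$$

So $|G(1/n)|\le C$ for $n\ge n_0$. On $[0,1/n_0]$ these points have spacing at most $n_0^{-2}$, and Markov's inequality for polynomials gives $\sup|G'|\le2q^2n_0\sup|G|$. Hence $\sup|G|\le2C$ there, and $\sup|G^{(r)}|\le2C(2q^2n_0)^r$.

Taylor's theorem gives the expansion, with $|\nu_i(Q)|\le Cp^C$ and error at most $Cp^Cn^{-\tau-1}$. For $n<n_0$ this error bound holds trivially after increasing $C$. The Chebyshev coefficients of a smooth function decay faster than any power, so the expansion extends to all smooth $Q$.

The same argument, applied to the bounded quantity $\mathbb E[\mathrm{fix}(\gamma)-1]/n$, bounds $u_i(\gamma)$. ∎

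### 8.2. Bounds on Moments

Put $\theta=f(\sigma-1/2)$, and define
$$\nu^*(Q)=\sum_{i=1}^N\ \sum_{\lambda}x_\lambda Q(x_\lambda),$$
where $\lambda$ runs over the eigenvalues of $X_{H_i}$ below $\Lambda$.

**Lemma 8.2.** *For all $j\ge0$ we have $\nu_i(x^j)\le C\theta^j$ when $i<\tau$, and $(\nu_\tau-\nu^*)(x^j)\le C\theta^j$.*

*Proof.* Take coefficients in (4). Multiplication by an exponential commutes with convolution, so
$$0\le\varphi^{*j}(y)\le C\theta^je^{-(\sigma-1/2)y}.$$
By (3) and Lemma 8.1, the classes in $\mathcal B$ contribute $O(\theta^j)$. So does $I_j$. Lemma 6.3 then settles the case $i<\tau$.

For $i=\tau$, consider a class $[\gamma]\notin\mathcal B$ and a minimal tangle $u^{-1}H_au$ containing $\gamma$. Associate to this pair the conjugacy class of $u\gamma u^{-1}$ in $H_a$. This is injective, because the centralizer of $\gamma$ is $\langle\gamma\rangle$. By Lemma 6.3, the classes outside $\mathcal B$ therefore contribute at most
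$$\sum_{a=1}^N\sum_{[\gamma]\text{ in }H_a}W(\gamma)\varphi^{*j}(\ell(\gamma))=\sum_{a=1}^N\frac1{2\pi i}\int_{\mathrm{Re}\,z=2}\frac{Z_{H_a}'}{Z_{H_a}}(z)\,f(z-1/2)^j\,dz,$$
where on the left the weights are computed in $H_a$.

By the Borel–Carathéodory inequality, each logarithmic derivative grows at most polynomially in $\sigma\le\mathrm{Re}\,z\le2$, away from its finitely many poles. The function $f$ decays rapidly in vertical strips. So we may move the contour to $\mathrm{Re}\,z=\sigma$. The residues sum to $\nu^*(x^{j-1})$, and the new integrals are $O(\theta^j)$. ∎

### 8.3. A Positivity Lemma

Call $Q\in C^\infty[0,1]$ *outer* if it vanishes in a neighbourhood of $[0,\theta]$. The next lemma plays the role of the sidestepping lemma of [F] and [FK], which also exploits the positivity of the first surviving coefficient.

**Lemma 8.3.** *Let $\nu$ be a linear functional bounded in some $C^r$ norm. Suppose that $\nu(Q)\ge0$ for all outer $Q\ge0$, and that $\nu(x^j)\le C\theta^j$ for all $j$. Then $\nu$ vanishes on outer functions.*

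*Proof.* Let $|Q|\le1$, with $Q=0$ on $[0,\theta_2]$, and take $\theta<\theta_1<\theta_2$. Choose an outer $h$ with $0\le h\le1$ and $h=1$ on $[\theta_1,1]$. Then $|Q|\le h\cdot(x/\theta_2)^j$, and so
$$|\nu(Q)|\le\theta_2^{-j}\big(\nu(x^j)-\nu((1-h)x^j)\big)\le C\theta_2^{-j}\big(\theta^j+j^r\theta_1^j\big).$$
Now let $j\to\infty$. ∎

### 8.4. Completion of the Proofs

*Proof of Theorems 3.1 and 3.2.* The finiteness of $N$ is part of Corollary 4.3.

If $\nu_{-1},\dots,\nu_{i-1}$ vanish on outer functions, then $\nu_i(Q)=\lim n^i\mu_n(Q)\ge0$ for outer $Q\ge0$. By induction and Lemmas 8.2 and 8.3, every $\nu_i$ with $i<\tau$ vanishes on outer functions. Hence $\nu_\tau(Q)=\lim n^\tau\mu_n(Q)$ for outer $Q$.

The events $A_i(F)$ are disjoint. So Lemmas 7.1 and 7.2, with $\epsilon\to0$, show that $\nu_\tau(Q)\ge\nu^*(Q)$ for outer $Q\ge0$. Applying Lemma 8.3 to $\nu_\tau-\nu^*$ gives
$$\lim_{n\to\infty}n^\tau\mu_n(Q)=\nu^*(Q)\qquad\text{for all outer }Q.\tag{5}$$

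Choose an outer $Q\ge0$ with $xQ(x)=1$ on $[x_\Lambda,1]$, and set
$$S=\sum_{\lambda\text{ new}}x_\lambda Q(x_\lambda),\qquad S'=\sum_{i=1}^Nm_i\,\mathbb 1_{A_i(F)}.$$
Let $S''$ be the number of new eigenvalues below $\Lambda$. For large $F$ and $n$, Lemma 7.2 gives $S'\le S''\le S$. By (5) and Lemma 7.1, both $\mathbb E S$ and $\mathbb ES'$ equal $(\sum_im_i+o(1))n^{-\tau}$. Since $S''-S'$ is a non-negative integer,
$$\mathrm{Prob}[S''\ne S']\le\mathbb E[S-S']=o(n^{-\tau}).$$

Each $m_i$ is positive, so Theorem 3.1 follows from Lemma 7.1. For Theorem 3.2, take $F$ large enough for the given $\epsilon$ and $C_i$, and let $A_i=A_i(F)\cap\{S''=S'\}$. ∎

*Proof of Corollary 3.3.* By Corollary 4.3, we can choose $s\in(\max(1/2,\delta_{2g-2}),1)$ such that $\Lambda_0=s(1-s)$ is less than the first positive eigenvalue of $X$. Then $\Lambda_0$ is regular, and $\Gamma$ is the only minimal tangle. So $\tau=2g-2$ and $N=1$. Apply Theorem 3.2 with $C_1=X$. On $A_1$ the cover has a component of degree one, so it is disconnected. ∎
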